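\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\C{\mathbb C}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\CA{\mathcal A}
\def\CC{\mathcal C}
\def\CL{\mathcal L}
\def\CU{\mathcal U}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[The Jones index for matrix ultraproducts]{On the Jones index for ultraproducts of matrix algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite index subfactor of a tracial ultraproduct of matrix algebras is extremal and has integer index. The method also shows that every fusion category of bimodules over such an ultraproduct comes from a Kac algebra, and that these ultraproducts fall into continuum many commensurability classes.
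\end{abstract}

\maketitle

Jones showed in \cite{Jns1983} that the index of a subfactor of a $II_1$ factor is either of the form $4\cos^2(\pi/n)$ or at least $4$, and that all these values occur in the hyperfinite factor $R$. They therefore occur in the ultrapower $R^\omega$ as well. Which of them occur in the other basic ultraproduct, $P=\prod_\omega M_{n_j}(\C)$? To our knowledge, none of Jones' values had been ruled out for any such $P$. We prove here that every non-integer is ruled out. In fact, the left and right dimensions of any non-zero bifinite $P$-$P$-bimodule are one and the same positive integer. The subfactors and bimodules are arbitrary: they need bear no relation to the algebras $M_{n_j}(\C)$, and no set-theoretic hypothesis is made. The squares of positive integers occur as indices in every $II_1$ factor; we do not decide whether other integers can occur in $P$.

Factors having only integer indices have previously been built by deformation/rigidity methods - see \cite{Vs2009} and \cite{DprVs2011}. The work closest to ours is that of Ando and Goldbring \cite{AndGld2026}, who prove that every matrix ultraproduct has trivial fundamental group, and that of Alekseev and Thom \cite{AlkThm2026}, who independently prove this for an explicit family and show that isomorphisms preserve internal subalgebras. These papers treat isomorphisms and elementary equivalence, and both answer Popa's question of whether there are uncountably many non-isomorphic matrix ultraproducts. We use a theorem of \cite{AndGld2026}, together with the internality theorem of Alekseev, Liu and Thom \cite{AlkLiuThm2026}. The idea of recognising a tensor square root of a matrix ultraproduct is due to \cite{AndGld2026}. What is new here is that a finite index inclusion becomes a sum of isomorphisms on the $k$-th tensor roots, once $k$ is large compared with the index.

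The sections are arranged as follows. In \S 1 we fix notation and state the two results just mentioned. In \S 2 we show - see Proposition \ref{split} - that commuting representations of $SL_3(\Z)$ with factorial commutants give a tensor decomposition of a matrix ultraproduct. The heart of the paper is \S 3, which describes - see Proposition \ref{roots} - a finite index inclusion of one matrix ultraproduct in another. Our main results - see Theorems \ref{bimod} and \ref{index} - are deduced from this in \S 4. Subfactors of finite depth are the subject of \S 5 - see Theorem \ref{kac}. Lastly, \S 6 gives applications - see Theorem \ref{comm} and Corollary \ref{pseudo} - to commensurability and to factors elementarily equivalent to matrix ultraproducts.

\section{Matrix ultraproducts and two rigidity theorems}

This section sets up our language and records the two recent theorems on which we depend.

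By a family $K=(K_j)_{j\in J}$ we mean a family of non-zero finite-dimensional Hilbert spaces, indexed by a set $J$ that carries an ultrafilter $\omega$. All limits in $j$ are taken along $\omega$. We write $M(K)$ for the tracial ultraproduct $\prod_\omega\CL(K_j)$. If $\dim K_j\to\infty$, this is a $II_1$ factor and is called a \emph{matrix ultraproduct}; otherwise it is a matrix algebra. We write $K\sim K'$ if $\dim K_j'/\dim K_j\to1$. Projections in $M(K)$ lift to families of projections, so the amplification of a matrix ultraproduct $M(K)$ by $t>0$ is an $M(K')$ with $\dim K'_j/\dim K_j\to t$. The usual and the normalised traces on matrices are $\Tr$ and $\tr$, the trace of a finite factor is $\tau$, and \emph{all commutants are relative commutants}.

Given unital $*$-subalgebras $B_j\subseteq\CL(K_j)$, the von Neumann subalgebra $\prod_\omega B_j$ of $M(K)$ is said to be \emph{internal}. The trace preserving conditional expectation onto it is induced by those onto the $B_j$. Averaging over the unitary groups of the $B_j$ shows that its commutant is $\prod_\omega B_j'$.

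Tensor products of families are formed coordinatewise. The algebra $M(L^1\otimes\cdots\otimes L^k)$ contains a copy of each $M(L^i)$, which we call its $i$-th \emph{leg}. The expectation onto the commutant of a leg is induced by the normalised partial trace. Since partial traces commute, the commutant of any set of legs is $M(\cdot)$ of the tensor product of the remaining $L^i$. Also, $\tau(xy)=\tau(x)\tau(y)$ if $x$ lies in a leg and $y$ in its commutant.

Suppose that $K\sim K'$ and that $w_j:K_j\to K_j'$ are contractions with $\tr(w_j^*w_j)\to1$. Then $(x_j)\mapsto(w_jx_jw_j^*)$ is an isomorphism of $M(K)$ onto $M(K')$. Isomorphisms of this form will be called \emph{spatial}, and they exist whenever $K\sim K'$. Inverses, composites and tensor products of spatial isomorphisms are spatial. A spatial automorphism is inner.

Throughout, $\Gamma$ denotes $SL_3(\Z)$. This group is finitely presented and has property (T) - see \cite{BkkHrpVlt2008}.

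\begin{theorem}[{\cite[Theorem B]{AlkLiuThm2026}}]\label{internal}
If $\pi$ is a homomorphism from $\Gamma$ to the unitary group of a matrix ultraproduct, then the commutant of $\pi(\Gamma)$ is internal.
\end{theorem}

This is proved in \cite{AlkLiuThm2026} for all Kazhdan groups, with $J=\N$. Other index sets are needed only for Corollary \ref{pseudo}, and are dealt with as follows. Fix a finite presentation of $\Gamma$ with generating set $S$. For a tuple $u=(u_s)_{s\in S}$ of unitaries, put
$$
T_u(x)=\frac12x+\frac1{4|S|}\sum_{s\in S}(u_sxu_s^*+u_s^*xu_s).
$$
Property (T) gives $0<c<1$ such that $\|T_u^m(x)-E(x)\|_2\leq c^m\|x\|_2$ whenever $u$ is a tuple in a finite factor that satisfies the relations, $E$ being the expectation onto its commutant.

For each $r$ there is then a $\delta_r>0$ with the following property. If a tuple $u$ of unitary matrices satisfies the relations to within $\delta_r$ in $\|\cdot\|_2$, there is a unital $*$-subalgebra $B$ with $\|T_u^m(x)-E_B(x)\|_2\leq2c^m$ for all $m\leq r$ and all contractions $x$. Indeed, a sequence of counterexamples would contradict the case $J=\N$.

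For general $J$, lift the generators of $\pi(\Gamma)$ to tuples $u_j$ of unitary matrices. Choose $B_j$ as above, using the largest $r\leq\dim K_j$ for which $u_j$ qualifies. These values of $r$ tend to infinity, so the $E_{B_j}$ induce $\lim_mT_u^m=E$, as required.

\begin{theorem}[{\cite[Theorems 2.5 and 2.6]{AndGld2026}}]\label{four}
Let $\CU$ be a free ultrafilter on $\N$ and let $r_i$ be positive integers with $\lim_\CU r_i=\infty$. If $\prod_\CU M_{r_i}(\C)$ is elementarily equivalent to $\prod_\CU M_{4^i}(\C)$, then there are integers $l_i$ with $\lim_\CU r_i/4^{l_i}=1$.
\end{theorem}

We use this theorem in the following form. Define
$$
\ell(K)=\lim\,\log_4\dim K_j\in\R/\Z.
$$

\begin{corollary}\label{ell}
If the matrix ultraproducts $M(K)$ and $M(K')$ are isomorphic, then $\ell(K)=\ell(K')$. The two index sets and ultrafilters may differ.
\end{corollary}

\begin{proof}
Amplifying both factors by the same number, we may assume that $\ell(K)=0$, and then that $\dim K_j=4^{l_j}$ for integers $l_j$. By \L o\'s' theorem, $M(K)$ is elementarily equivalent to $\prod_\CU M_{4^i}(\C)$, where $\CU$ is the image of $\omega$ under $j\mapsto l_j$. The space of complete theories of tracial von Neumann algebras is metrisable. So we can select a sequence $r_i\to\infty$ from among the numbers $\dim K'_j$ such that the theory of $M_{r_i}(\C)$ converges to that of $M(K')$ and $\log_4r_i$ converges to $\ell(K')$ in $\R/\Z$. Theorem \ref{four} now gives $\ell(K')=0$.
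\end{proof}

\section{Tensor decompositions of $M(K)$}

Here we collect the facts about legs that \S 3 requires. The main one is the following proposition. Related statements about two commuting algebras appear in \cite{AndGld2026} and \cite{AlkThm2026}.

\begin{proposition}\label{split}
Let $\pi_1,\cdots,\pi_k$ be homomorphisms from $\Gamma$ to the unitary group of a matrix ultraproduct $M(K)$. Suppose that their ranges commute with each other and that each $\pi_i(\Gamma)'$ is a factor. Then there is a spatial isomorphism of $M(K)$ onto some $M(L^1\otimes\cdots\otimes L^k\otimes L^0)$ which carries $\pi_i(\Gamma)''$ onto the leg $M(L^i)$ for $1\leq i\leq k$.
\end{proposition}

Call a map $M(L)\to M(K)$ \emph{liftable} if it is induced by unital completely positive maps $\CL(L_j)\to\CL(K_j)$. Inclusions of legs, partial traces and composites of liftable maps are liftable. So are spatial isomorphisms, as is seen from the maps $x\mapsto w_jxw_j^*+\tr(x)(1-w_jw_j^*)$. The next lemma is proved by the averaging method of Christensen \cite{Chr1979}, with a small change of dimension allowed as in \cite{GwrHtm2017}.

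\begin{lemma}\label{lift}
Let $\phi:M(L)\to M(K)$ be a liftable unital $*$-homomorphism. There are a family $L'$ and a spatial isomorphism $\alpha:M(K)\to M(L\otimes L')$ such that $\alpha(\phi(x))=x\otimes1$ for all $x$. In particular, a liftable isomorphism is spatial.
\end{lemma}

\begin{proof}
Let the maps $\phi_j$ induce $\phi$. By Stinespring's theorem, $\phi_j(x)=v_j^*(x\otimes1)v_j$ for an isometry $v_j:K_j\to L_j\otimes F_j$, with $F_j$ finite-dimensional. Put $p_j=v_jv_j^*$ and, for this proof, write $|y|_j^2=\Tr(y^*y)/\dim K_j$. For a unitary $u$ on $L_j$,
$$
|(u\otimes1)p_j(u\otimes1)^*-p_j|_j^2=2-2\tr(\phi_j(u)\phi_j(u)^*).
$$
The supremum of the right side over $u$ tends to $0$, because $\phi$ takes unitaries to unitaries. Hence the average $h_j\in1\otimes\CL(F_j)$ of the projections $(u\otimes1)p_j(u\otimes1)^*$ satisfies $|h_j-p_j|_j\to0$.

The spectral projection $f_j$ of $h_j$ for $[\frac12,1]$ is a projection nearest to $h_j$ in Hilbert-Schmidt norm, so $|f_j-p_j|_j\to0$. Its range is $L_j\otimes L_j'$ for a subspace $L_j'$ of $F_j$. Since $|\Tr f_j-\Tr p_j|\leq\Tr((f_j-p_j)^2)$, we have $L\otimes L'\sim K$. The contractions $w_j=f_jv_j:K_j\to L_j\otimes L_j'$ satisfy $|w_j-v_j|_j\to0$. They therefore define a spatial isomorphism $\alpha$ with $\alpha^{-1}(x\otimes1)=\phi(x)$.

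If $\phi$ is onto, then $M(L')=\C$, so that $\dim L_j'\to1$ and $\phi=\alpha^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
The algebras $D_i=\pi_i(\Gamma)''$ commute with each other. Fix $i$ and use Theorem \ref{internal} to write $\pi_i(\Gamma)'=\prod_\omega B_j$. This is a factor, so the largest trace of a minimal central projection of $B_j$ tends to $1$. Cutting by such projections gives a spatial isomorphism of $M(K)$ onto an algebra with two legs, which takes $\pi_i(\Gamma)'$ to one leg and hence $D_i$ to the other. Thus $D_i$ is the range of a liftable unital $*$-homomorphism $\phi_i:M(L^i)\to M(K)$.

Suppose inductively that $M(K)$ has been spatially identified with $M(L^1\otimes\cdots\otimes L^{i-1}\otimes K')$ so that $D_1,\cdots,D_{i-1}$ are the first $i-1$ legs. Then $D_i$ lies in the last leg $M(K')$. Composing with a partial trace shows that $\phi_i$ is liftable as a map into $M(K')$. Lemma \ref{lift} now splits off $D_i$ as a further leg.
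\end{proof}

The next lemma is a mixing property of legs, of the kind that goes back to \cite{Ppa1983}.

\begin{lemma}\label{mix}
Let $A$ and $B$ be the two legs of $M(L\otimes L')$, and let $y\in M(L\otimes L')$. Suppose that $\tau(yab)=0$ for all $a\in A$ and $b\in B$, and that $Ay\subseteq y_1A+\cdots+y_rA$ for some $y_1,\cdots,y_r\in M(L\otimes L')$. Then $y=0$.
\end{lemma}

\begin{proof}
We may assume that $y$ is represented by contractions. In the $j$-th coordinate, with $j$ suppressed from the notation, take a Schmidt decomposition
$$
y=\sum_\alpha s_\alpha\,a_\alpha\otimes b_\alpha,\qquad s_1\geq s_2\geq\cdots\geq0,
$$
where the $a_\alpha$ and the $b_\alpha$ are orthonormal for the normalised traces. The matrix $s_1a_1=(\id\otimes\tr)(y(1\otimes b_1^*))$ has operator norm at most $\|y\|\,\|b_1\|_1\leq1$, and so likewise has $s_1b_1$. Since $\tr(y((s_1a_1)^*\otimes(s_1b_1)^*))=s_1^3$, the first hypothesis shows that $s_1\to0$.

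For $w\in\CL(L_j\otimes L'_j)$, put $w_\alpha=(\id\otimes\tr)(w(1\otimes b_\alpha^*))$. Then $(\id\otimes\tr)(w^*(u\otimes1)y)=\sum_\alpha s_\alpha w_\alpha^*ua_\alpha$. Integrating over the unitary group of $L_j$ gives
$$
\int\|(\id\otimes\tr)(w^*(u\otimes1)y)\|_2^2\,du=\sum_\alpha s_\alpha^2\|w_\alpha\|_2^2\leq s_1^2\|w\|_2^2.
$$
Apply this with $w$ the coordinates of $y_1,\cdots,y_r$, and sum. We obtain a unitary $u\in A$ with $E_A(y_t^*uy)=0$ for $1\leq t\leq r$. Thus $uy$ is orthogonal to $y_1A+\cdots+y_rA$, in which it lies.
\end{proof}

Finally we need a supply of representations of $\Gamma$. As in \cite{AndGld2026}, the prime number theorem takes care of the dimensions.

\begin{lemma}\label{supply}
Let $M(K)$ be a matrix ultraproduct and $k\geq1$. There are a family $L$ with $L^{\otimes k}\sim K$ and a homomorphism $\pi$ from $\Gamma$ to the unitary group of $M(L)$ such that, for every family $L'$, the group $\pi(\Gamma)\otimes1$ and the leg $M(L)$ have the same commutant in $M(L\otimes L')$.
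\end{lemma}

\begin{proof}
For a prime $p$, the group $\Gamma$ maps onto $SL_3({\mathbb F}_p)$, which is doubly transitive on the projective plane over ${\mathbb F}_p$. The functions of mean zero on this plane therefore carry an irreducible unitary representation of $\Gamma$ of dimension $p^2+p$. Let $(\pi_j,L_j)$ be this representation for the least $p$ with $(p^2+p)^k\geq\dim K_j$. The ratio of consecutive primes tends to $1$, so $L^{\otimes k}\sim K$.

The invariant vectors for the conjugation action of $\Gamma$ on $\CL(L_j\otimes L'_j)$ form $1\otimes\CL(L'_j)$. By property (T), the $\|\cdot\|_2$-distance from a matrix $x$ to this subspace is at most a fixed multiple of $\max_{s\in S}\|[\pi_j(s)\otimes1,x]\|_2$. So $\pi=(\pi_j)$ has the stated property.
\end{proof}

\section{Finite index inclusions of matrix ultraproducts}

The following notation is in force in this section and the next two. Given a matrix ultraproduct $P$ and an integer $k$, we use Lemma \ref{supply} to identify $P$ spatially with $M(L^{\otimes k})$. We put $A=M(L)$, and let $\iota_i:A\to P$ be the inclusion of the $i$-th leg, $A_i=\iota_i(A)$ and $\Gamma_i=\iota_i(\pi(\Gamma))$. Thus
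\begin{equation}\label{legs}
\Big(\bigcup_{h\neq i}\Gamma_h\Big)'\cap P=A_i
\qquad\text{and}\qquad
\Big(\bigcup_{h}\Gamma_h\Big)'\cap P=\C.
\end{equation}
Permuting the tensor factors gives a unitary representation $\sigma\mapsto u_\sigma$ of the alternating group $\Alt(k)$ in $P$, with $u_\sigma\iota_i(a)u_\sigma^*=\iota_{\sigma(i)}(a)$.

\begin{proposition}\label{roots}
Let $P$ be a subfactor of finite index $\lambda$ in a matrix ultraproduct $Q$, whose index set and ultrafilter may differ from those of $P$. Let $k\geq3\lambda^2+3$. Then the identity of $Q$ is a finite sum of projections $q$, each of which commutes with all the $A_i$, has $\tau(q)\geq\lambda^{-1}$, and has the following property. There are a family $L'$, an isomorphism $\psi:A\to M(L')$ and a spatial isomorphism $\Phi:qQq\to M(L'^{\otimes k})$ such that
$$
\Phi(\iota_i(a)q)=\iota_i'(\psi(a))\qquad(a\in A,\ 1\leq i\leq k),
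$$
where $\iota_i'$ is the inclusion of the $i$-th leg of $M(L'^{\otimes k})$.
\end{proposition}

Let $E:Q\to P$ be the trace preserving conditional expectation. We recall from \cite[\S\S 1, 2]{PmsPpa1986} that the index of an inclusion of $II_1$ factors is the least $\lambda$ such that $E(x)\geq\lambda^{-1}x$ for all $x\geq0$. When it is finite, the larger factor is finitely generated as a right module over the smaller one.

The proof of the proposition rests on two lemmas, both under its hypotheses. The argument with the subspaces $S_i$ in the first of them is familiar from the study of commuting Hamiltonians - see \cite{BrvVyl2005}.

\begin{lemma}\label{cut}
The identity of $Q$ is a finite sum of projections $q$ with the following properties.
\begin{enumerate}
\item $\tau(q)\geq\lambda^{-1}$, and $q$ commutes with all the $A_i$ and all the $u_\sigma$.
\item There is a spatial identification $qQq=M(L^1\otimes\cdots\otimes L^k)$ in which the $i$-th leg $D_i$ is the bicommutant of $\Gamma_iq$ and contains $A_iq$.
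\end{enumerate}
\end{lemma}

\begin{proof}
Let $C=(\bigcup_i\Gamma_i)'\cap Q$. By (\ref{legs}), $E(C)=\C$. A non-zero projection $e\in C$ therefore satisfies $\tau(e)1=E(e)\geq\lambda^{-1}e$, so that $\tau(e)\geq\lambda^{-1}$. It follows that $\dim C\leq\lambda^2$.

The $u_\sigma$ normalise $C$. The simple group $\Alt(k)$ contains $(\Z/3)^{\lfloor k/3\rfloor}$, so it has no non-trivial representation of dimension less than $\lfloor k/3\rfloor$. As $\lfloor k/3\rfloor>\lambda^2$, we conclude that \emph{every $u_\sigma$ commutes with $C$}.

Let $Z_i$ be the centre of $\Gamma_i'\cap Q$. It commutes with $\Gamma_i$, with $C$, and with $A_h$ for $h\neq i$. So it lies in the centre of $C$. Since $u_\sigma Z_iu_\sigma^*=Z_{\sigma(i)}$, all the $Z_i$ are equal to a single finite-dimensional algebra $Z$. This algebra then commutes with every $A_h$.

Fix a minimal projection $z$ of $Z$. Each $\Gamma_iz$ has a factor as its commutant in $zQz$. Proposition \ref{split} therefore gives a spatial identification
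$$
zQz=M(L^1\otimes\cdots\otimes L^k\otimes L^0),
$$
in which the bicommutant of $\Gamma_iz$ is the leg $\widetilde D_i=M(L^i)$. The leg $M(L^0)$ is $Cz$, which is finite-dimensional. So we may take $L^0_j=\C^\mu$ for a fixed integer $\mu$.

Now $A_iz$ commutes with $\Gamma_hz$, and hence with $\widetilde D_h$, for $h\neq i$. So it is contained in $M(L^i\otimes L^0)=\widetilde D_i\otimes M_\mu(\C)$. Let $S_i$ be the smallest subspace of $M_\mu(\C)$ such that $A_iz\subseteq\widetilde D_i\otimes S_i$. It is closed under adjoints. Conjugation by $u_\sigma$ takes $A_iz$ to $A_{\sigma(i)}z$ and $\widetilde D_i$ to $\widetilde D_{\sigma(i)}$, and it fixes $M_\mu(\C)=Cz$ pointwise. Hence $S_1=S_2=\cdots=S_k$.

On the other hand, $S_1$ commutes with $S_2$. To see this, write elements of $A_1z$ and $A_2z$ as $\sum_sx_sc_s$ and $\sum_ty_tc_t'$. Here $c_s,c'_t\in M_\mu(\C)$, the $x_s\in\widetilde D_1$ are linearly independent, and so are the $y_t\in\widetilde D_2$. The coefficients $c_s$ and $c_t'$ that arise in this way span $S_1$ and $S_2$ respectively. The two elements commute, so $\sum_{s,t}x_sy_t[c_s,c_t']=0$. Multiplication is injective on the algebraic tensor product of distinct legs, because the trace is multiplicative on them. So every $[c_s,c'_t]$ vanishes.

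Thus the common value of the $S_i$ lies in a maximal abelian $*$-subalgebra of $M_\mu(\C)$. The minimal projections $q$ of this subalgebra add up to $z$, lie in $C$, and commute with all the $A_i$. Cutting by $q$ removes the leg $M(L^0)$ and gives (2), with $D_i=\widetilde D_iq$. Letting $z$ vary completes the proof.
\end{proof}

\begin{lemma}\label{onto}
For $q$ and $D_i$ as in Lemma \ref{cut}, we have $A_iq=D_i$.
\end{lemma}

\begin{proof}
An element of $D_i$ commutes with $\Gamma_h$ for $h\neq i$, so $E(D_i)\subseteq A_i$ by (\ref{legs}). Also $E(q)=\tau(q)1$. Hence
$$
E_i(x)=\tau(q)^{-1}E(x)q
$$
defines the trace preserving conditional expectation of $D_i$ onto $A_iq$, and $E_i(x)\geq\lambda^{-1}x$ for $x\geq0$. So $A_iq\subseteq D_i$ is an inclusion of $II_1$ factors of finite index. Conjugating by the $u_\sigma q$ shows that this index, say $\kappa$, does not depend on $i$.

Suppose that $\kappa>1$. Then $\kappa\geq2$ by \cite{Jns1983}, so the Jones projection $e$ of $A_iq\subseteq D_i$ has normalised trace at most $\frac12$. Choose a partial isometry $v$ in the basic construction with $v^*v=e$ and $vv^*\leq1-e$. By \cite[Lemma 1.2]{PmsPpa1986}, $v=xe$ for some $x\in D_i$, and then $E_i(x)=0$ and $E_i(x^*x)=q$. After rescaling, we have elements $x_i\in D_i$ with
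$$
E(x_i)=0\qquad\text{and}\qquad E(x_i^*x_i)=1.
$$

We claim that $y=E(x_i^*x_h)$ vanishes for $h\neq i$, and we verify the two hypotheses of Lemma \ref{mix} for the leg $A_i$ of $P$. Note that $x_h$ commutes with $A_i$. Choose $m_1,\cdots,m_r\in D_i$ with $D_i=\sum_tm_tA_i$. For $a\in A_i$, write $ax_i^*=\sum_tm_ta_t$ with $a_t\in A_i$. Then
$$
ay=\sum_tE(m_ta_tx_h)=\sum_tE(m_tx_h)a_t,
$$
so that $A_iy\subseteq\sum_tE(m_tx_h)A_i$. Next, for $a\in A_i$ and $b\in A_i'\cap P$,
$$
\tau(yab)=\tau(x_i^*x_hab)=\tau\big((x_i^*a)(x_hbq)\big).
$$
The element $x_hbq$ of $qQq$ commutes with $\Gamma_iq$, and therefore with $D_i$. The element $x_i^*a$ lies in the leg $D_i$, and its trace is $\tau(E(x_i^*)a)=0$. So $\tau(yab)=0$, and the claim follows.

The closures of $x_1P,\cdots,x_kP$ are thus $k$ mutually orthogonal copies of the right $P$-module $L^2(P)$ in $L^2(Q)$. This gives $\lambda\geq k$, contrary to the choice of $k$. Hence $\kappa=1$.
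\end{proof}

\begin{proof}[Proof of Proposition \ref{roots}]
Take the projections $q$ of Lemma \ref{cut} and put $L'=L^1$. By Lemma \ref{onto}, $\psi(a)=\iota_1(a)q$ defines an isomorphism of $A$ onto $D_1=M(L')$.

For each $i$ choose $\sigma\in\Alt(k)$ with $\sigma(1)=i$. Conjugation by the unitary $u_\sigma q$ of $qQq$ restricts to an isomorphism $\beta_i:M(L')\to M(L^i)$ with $\beta_i(\psi(a))=\iota_i(a)q$. This map is the composite of the inclusion of a leg, an inner automorphism and a partial trace. So it is liftable, and hence spatial by Lemma \ref{lift}. Now take $\Phi=\beta_1^{-1}\otimes\cdots\otimes\beta_k^{-1}$.
\end{proof}

\section{The structure of bifinite bimodules}

We now apply Proposition \ref{roots} to a non-zero $P$-$P$-bimodule $H$ that is bifinite, meaning that its right dimension $d$ and left dimension $d'$ are finite. As a right module, $H=p(\C^r\otimes L^2(P))$ for a projection $p\in M_r(P)$ with $(\Tr\otimes\tau)(p)=d$. The left action is a unital embedding
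$$
\rho:P\to Q=pM_r(P)p,
$$
whose range has index $dd'$. We view vectors of $H$ as columns, so that $\xi^*\eta\in L^1(P)$ for $\xi,\eta\in H$. Say that $k$ is \emph{admissible} for $H$ if $k\geq3(dd')^2+3$ and $4^k>\max\{d,d'\}$. Such a $k$ is also admissible for the conjugate bimodule $\overline H$.

Let $\CA\subseteq P$ be the $*$-algebra generated by the $A_i$. It is their algebraic tensor product, and $\CA'\cap P=\C$. Each $\theta\in\Aut(A)$ gives an automorphism $\theta^{\otimes k}$ of $\CA$, and we set
$$
F_\theta(H)=\{\xi\in H:x\xi=\xi\,\theta^{\otimes k}(x)\text{ for all }x\in\CA\}.
$$
If $\theta=\Ad(v)\circ\theta'$, then right multiplication by $v^{\otimes k}$ maps $F_\theta(H)$ isometrically onto $F_{\theta'}(H)$. Choose a representative $\theta_g$ of each $g\in\Out(A)$, with the identity automorphism representing the identity element, and write $F_g(H)$ for $F_{\theta_g}(H)$.

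\begin{proposition}\label{basis}
If $k$ is admissible for $H$, then $\xi\otimes x\mapsto\xi x$ defines a unitary isomorphism of right $P$-modules
$$
\bigoplus_{g\in\Out(A)}F_g(H)\otimes L^2(P)\longrightarrow H.
$$
\end{proposition}

\begin{proof}
Let $\xi\in F_g(H)$, $\eta\in F_h(H)$ and $y=\xi^*\eta$. Then $\theta_g^{\otimes k}(x)\,y=y\,\theta_h^{\otimes k}(x)$ for $x\in\CA$. So $|y|$ commutes with $\CA$, and $y$ is a scalar multiple of a unitary $u\in P$. If $y\neq0$, then $\Ad(u)$ restricts on the leg $A_1$ to $\theta_g\theta_h^{-1}$. This restriction is liftable, hence spatial by Lemma \ref{lift}, and hence inner. Thus $y=0$ if $g\neq h$. If $g=h$, then $y$ commutes with $\CA$ and is a scalar. This shows that the map is a well defined isometry.

For surjectivity, apply Proposition \ref{roots} to $\rho(P)\subseteq Q$, and let $q$, $L'$, $\psi$ and $\Phi$ be as there. Put $s=(\Tr\otimes\tau)(q)$. The normalised trace of $q$ in $Q$ is at least $(dd')^{-1}$, so $1/d'\leq s\leq d$. Since $\Phi$ is spatial,
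$$
\lim\frac{\dim L_j'}{\dim L_j}=s^{1/k}.
$$
But $\psi$ is an isomorphism of $M(L)$ onto $M(L')$. By Corollary \ref{ell}, $s$ is therefore an integral power of $4^k$. The admissibility of $k$ forces $s=1$.

Hence $L'\sim L$. Choose a spatial isomorphism $\gamma:M(L')\to A$ and put $\theta=\gamma\circ\psi\in\Aut(A)$. The spatial isomorphism $\gamma^{\otimes k}\circ\Phi:qQq\to P$ takes $\rho(x)q$ to $\theta^{\otimes k}(x)$ for $x\in\CA$. As $s=1$, there is also a column $\xi_q$ over $P$ with $\xi_q^*\xi_q=1$ and $\xi_q\xi_q^*=q$. The map $y\mapsto\xi_q^*y\xi_q$ is a second spatial isomorphism of $qQq$ onto $P$. The two differ by an inner automorphism of $P$. Multiplying $\xi_q$ on the right by a unitary, we may assume that they are equal. Then
$$
\rho(x)\xi_q=\xi_q\,\theta^{\otimes k}(x)\qquad(x\in\CA),
$$
that is, $\xi_q\in F_\theta(H)$. So $\xi_q$ lies in the range of our isometry. Since $\sum_q\xi_q\xi_q^*=p$, the $\xi_q$ generate $H$ as a right module.
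\end{proof}

We can now prove the two main results of the paper.

\begin{theorem}\label{bimod}
Let $P$ be a matrix ultraproduct. The left and right dimensions of any non-zero bifinite $P$-$P$-bimodule are equal, and their common value is a positive integer.
\end{theorem}

\begin{proof}
Choose an admissible $k$. Proposition \ref{basis} gives $d=\sum_g\dim F_g(H)$, which is an integer. Applied to $\overline H$, it gives $d'=\sum_g\dim F_g(\overline H)$. The map $\xi\mapsto\overline\xi$ takes $F_\theta(H)$ onto $F_{\theta^{-1}}(\overline H)$, so the two sums agree.
\end{proof}

\begin{theorem}\label{index}
Let $N$ be a subfactor of finite index in a matrix ultraproduct $P$. Then $[P:N]$ is an integer and $N\subseteq P$ is extremal. Moreover, $[P:N]\,\tau(e)$ is an integer for every projection $e\in N'\cap P$.
\end{theorem}

\begin{proof}
Put $\lambda=[P:N]$. Let $\tau'$ be the normalised trace of the commutant of $N$ in $\CL(L^2(P))$, and let $e\in N'\cap P$ be a non-zero projection. The $P$-$N$-bimodule $L^2(P)e$ has left dimension $\tau(e)$ and right dimension $\lambda\tau'(e)$. So the $P$-$P$-bimodule $L^2(P)e\otimes_NL^2(P)$ has left dimension $\lambda\tau(e)$ and right dimension $\lambda\tau'(e)$. By Theorem \ref{bimod} these are equal integers. The equality of $\tau$ and $\tau'$ on $N'\cap P$ is extremality, and the case $e=1$ shows that $\lambda$ is an integer.
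\end{proof}

\section{Subfactors of finite depth}

Proposition \ref{basis} constrains more than dimensions. By a fusion category of $P$-$P$-bimodules we mean a full subcategory of the bifinite bimodules that contains $L^2(P)$, is closed under finite direct sums, sub-bimodules, conjugates and $\otimes_P$, and has finitely many classes of irreducible objects. The example to keep in mind is the category generated by $L^2(P)\otimes_NL^2(P)$, for $N\subseteq P$ of finite depth.

\begin{theorem}\label{kac}
Every fusion category $\CC$ of bimodules over a matrix ultraproduct $P$ is unitarily monoidally equivalent to the representation category of a finite-dimensional Kac algebra.
\end{theorem}

\begin{proof}
By Woronowicz's reconstruction theorem \cite{Wrn1988}, it is enough to construct a unitary tensor functor from $\CC$ to finite-dimensional Hilbert spaces.

Let $D$ be the sum of the dimensions of the irreducible objects, one from each class. Choose a multiple $k$ of $D!$ that is admissible for all of them. Taking direct sums, we see that the conclusion of Proposition \ref{basis} holds for every object of $\CC$. Write $\Theta_g=\theta_g^{\otimes k}$, and let $G$ be the set of $g\in\Out(A)$ such that $F_g(H)\neq0$ for some $H\in\CC$. It contains the identity and has at most $D$ elements. If $\xi\in F_g(H)$ and $\eta\in F_h(H')$ are non-zero, then $\xi\otimes_P\eta$ is non-zero and
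\begin{equation}\label{prod}
x(\xi\otimes_P\eta)=(\xi\otimes_P\eta)\,\Theta_h\Theta_g(x)\qquad(x\in\CA).
\end{equation}
So $G$ is closed under products. It is therefore a subgroup, and its order divides $k$.

For $g,h\in G$ choose unitaries $v_{h,g}\in A$ with $\theta_h\theta_g=\Ad(v_{h,g})\circ\theta_{hg}$, taking $v_{h,g}=1$ if $g$ or $h$ is the identity. Then
$$
\theta_l(v_{h,g})\,v_{l,hg}=c(l,h,g)\,v_{l,h}\,v_{lh,g}
$$
for a normalised $3$-cocycle $c$ on $G$ with values in the circle. The unitaries $v_{h,g}^{\otimes k}$ satisfy the same identity, with $\Theta_l$ and $c^k$ in place of $\theta_l$ and $c$. Since $|G|$ divides $k$, the cocycle $c^k$ is a coboundary. Multiplying the $v_{h,g}^{\otimes k}$ by a suitable normalised $2$-cochain, we obtain unitaries $w_{h,g}\in\CA$ with
\begin{equation}\label{cocycle}
\Theta_h\Theta_g=\Ad(w_{h,g})\circ\Theta_{hg}
\qquad\text{and}\qquad
\Theta_l(w_{h,g})\,w_{l,hg}=w_{l,h}\,w_{lh,g}.
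\end{equation}

Put $F(H)=\bigoplus_{g\in G}F_g(H)$, a finite-dimensional subspace of $H$. Bimodule maps preserve each $F_g$, so $F$ is a $*$-functor, and $F(L^2(P))=\C$. Define $J_{H,H'}:F(H)\otimes F(H')\to F(H\otimes_PH')$ by
$$
J_{H,H'}(\xi\otimes\eta)=(\xi\otimes_P\eta)\,w_{h,g}\qquad(\xi\in F_g(H),\ \eta\in F_h(H')).
$$
By (\ref{prod}) and (\ref{cocycle}), the right side lies in $F_{hg}(H\otimes_PH')$. These maps are natural in $H$ and $H'$, and they are the obvious identifications when $H$ or $H'$ is $L^2(P)$.

Take orthonormal bases of $F(H)$ and $F(H')$ made up of vectors from the summands. By Proposition \ref{basis}, they are orthonormal bases of $H$ and $H'$ as right $P$-modules. Their products form such a basis of $H\otimes_PH'$, and remain one after right multiplication by unitaries. So $J_{H,H'}$ is an isometry, and it is onto by a count of dimensions.

Finally, let $\xi$, $\eta$ and $\zeta$ lie in summands indexed by $g$, $h$ and $l$. The two ways of applying $J$ twice to $\xi\otimes\eta\otimes\zeta$ give
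$$
(\xi\otimes_P\eta\otimes_P\zeta)\,\Theta_l(w_{h,g})\,w_{l,hg}
\qquad\text{and}\qquad
(\xi\otimes_P\eta\otimes_P\zeta)\,w_{l,h}\,w_{lh,g}.
$$
These agree by (\ref{cocycle}). So $(F,J)$ is a unitary tensor functor.
\end{proof}

\section{Application to commensurability and elementary equivalence}

Two $II_1$ factors are \emph{commensurable} if there is a non-zero bifinite bimodule between them. By \cite{AndGld2026} and \cite{AlkThm2026}, there are continuum many non-isomorphic matrix ultraproducts. We strengthen this as follows. Let $\widehat\Z$ be the profinite completion of $\Z$, and put
$$
\widehat\ell(K)=\lim\,\lfloor\log_4\dim K_j\rfloor\in\widehat\Z.
$$

\begin{theorem}\label{comm}
If the matrix ultraproducts $M(K)$ and $M(K')$ are commensurable, then $\widehat\ell(K)-\widehat\ell(K')\in\Z$. Consequently, there are continuum many mutually non-commensurable matrix ultraproducts over $\N$.
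\end{theorem}

\begin{proof}
Amplification changes $\widehat\ell$ by an integer. So we may assume that $P=M(K)$ is a subfactor of finite index $\lambda$ in $Q=M(K')$. Let $\varepsilon,\varepsilon'\in[0,1]$ be the limits of the fractional parts of $\log_4\dim K_j$ and $\log_4\dim K_j'$.

For $k\geq3\lambda^2+3$, take $q$ and $L'$ as in Proposition \ref{roots}. Then $(\dim L_j)^k/\dim K_j\to1$ and $(\dim L'_j)^k/\dim K_j'\to\tau(q)$, while $\ell(L)=\ell(L')$ by Corollary \ref{ell}. Multiplying this last equality by $k$ gives, in $\R/k\Z$,
$$
\widehat\ell(K)+\varepsilon=\widehat\ell(K')+\varepsilon'+\log_4\tau(q).
$$
Hence $\widehat\ell(K)-\widehat\ell(K')$ is congruent modulo $k$ to an integer of absolute value at most $1+\log_4\lambda$. One such integer serves for infinitely many $k$ of the form $m!$, and the difference is then equal to it.

Every element of $\widehat\Z$ is the limit of an increasing sequence $(l_j)$ of positive integers, and is then the value of $\widehat\ell$ on the family $(\C^{4^{l_j}})$. It remains to note that $\widehat\Z/\Z$ has the cardinality of the continuum.
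\end{proof}

We end by observing that integrality of the index holds throughout the elementary class of a matrix ultraproduct. By the L\"owenheim-Skolem theorem, this class contains factors with separable predual.

\begin{corollary}\label{pseudo}
Theorems \ref{bimod} and \ref{index} hold for every $II_1$ factor $P$ that is elementarily equivalent to a matrix ultraproduct.
\end{corollary}

\begin{proof}
By the Keisler-Shelah theorem \cite[Theorem 5.7]{BenBrnHnsUsv2008}, some ultrapower $P^{\mathcal V}$ is isomorphic to an ultrapower of a matrix ultraproduct. The latter is itself a matrix ultraproduct, over the product of the two index sets.

A bifinite $P$-$P$-bimodule with dimensions $d$ and $d'$ is given by an embedding $P\to pM_r(P)p$ of index $dd'$, where $(\Tr\otimes\tau)(p)=d$. The induced embedding $P^{\mathcal V}\to pM_r(P^{\mathcal V})p$ has the same index, since a Pimsner-Popa basis for the first is one for the second. It thus gives a $P^{\mathcal V}$-$P^{\mathcal V}$-bimodule with the same two dimensions, to which Theorem \ref{bimod} applies. The proof of Theorem \ref{index} used nothing about $P$ beyond the conclusion of Theorem \ref{bimod}.
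\end{proof}

\end{document}
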